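\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{mcor}[mthm]{Corollary}
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}[pro]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[pro]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Conf}{Conf}

\title{Cubulated groups and open negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{center}
\begin{minipage}{0.8\textwidth}
\textsc{Abstract.} We show that every nonpositively curved cube complex of bounded valence has the homotopy type of a complete Riemannian manifold with sectional curvature at most $-1$. No assumption is made on the hyperplanes. We also show that every cocompactly cubulated group acts properly on a Hadamard manifold, and that a closed smooth manifold with a nonpositively curved cubulation carries a complete negatively curved metric once it is multiplied by a Euclidean space.
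\end{minipage}
\end{center}

\section*{Introduction}

A \emph{Hadamard manifold} is a complete, simply connected, finite-dimensional Riemannian manifold with sectional curvature $K\leq 0$. A cube complex is \emph{nonpositively curved} if its universal cover is CAT(0), and a group is \emph{cocompactly cubulated} if it acts properly and cocompactly on a CAT(0) cube complex. Nonpositive curvature is easy to produce for cube complexes, where it is a condition on links, and much harder to produce for Riemannian manifolds.

\medskip

Every countable group of finite cohomological dimension acts freely and properly on some $\R^n$. It is a basic open problem to decide which of these groups act freely and properly by isometries on a Hadamard manifold, that is, which are fundamental groups of complete manifolds with $K\leq 0$ (see Belegradek's article \cite{Bel1} and survey \cite{Bel2}). Let us review what is known, with cubulated groups in mind.

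\medskip

Concerning obstructions, some random hyperbolic groups fix a point in every Hadamard manifold (see \cite{Gro}, \cite{NS}). So do uniform lattices in $\mathrm{PGL}_3(\mathbb{Q}_p)$ (see \cite{Wang}, \cite{IN}). Thus a compact nonpositively curved polyhedron, even a $2$-dimensional one, need not have the homotopy type of a complete manifold with $K\leq 0$.

\medskip

Concerning cubulated groups, the usual route to a Hadamard manifold is linearity. By Haglund and Wise (see \cite{HW}), the fundamental group of a compact virtually special cube complex embeds in some $\mathrm{SL}_n(\mathbb{Z})$, so it acts properly on a symmetric space. By Agol's theorem (see \cite{Agol}), this covers the hyperbolic case. It cannot cover all cocompactly cubulated groups, since some of them are not residually finite (see \cite{Wise}) and some are infinite and simple (see \cite{BM}).

\medskip

Concerning smoothing, Gromov and Thurston (see \cite{GT}) and Ontaneda (see \cite{Ont}) turned certain singular metrics on closed manifolds into negatively curved Riemannian metrics. Davis, Okun and Zheng discuss whether a nonpositively curved piecewise Euclidean manifold has a Riemannian metric with $K\leq0$ (see \cite[Question B]{DOZ}). It need not: Davis, Januszkiewicz and Lafont found closed smooth $4$-manifolds with a nonpositively curved cubulation that have no such metric, even after multiplication by a torus (see \cite{DJL}, and \cite{Sta} for another obstruction).

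\medskip

In this article we solve the realization problem for all cocompactly cubulated groups, and for all groups acting freely on a CAT(0) cube complex of bounded valence.

\begin{mthm}\label{thm:main}
Let $\Gamma$ act freely on a CAT(0) cube complex $X$ whose vertices have valence at most $d$, where $d\geq2$. Then $X/\Gamma$ is homotopy equivalent to a complete Riemannian manifold of dimension $2d^2+d+2$ with $K\leq-1$.
\end{mthm}

\begin{mthm}\label{thm:torsion}
Every cocompactly cubulated group, with or without torsion, acts properly by isometries on a Hadamard manifold with $K\leq-1$.
\end{mthm}

The hyperplanes of $X/\Gamma$ may be one-sided, may cross themselves and may osculate in any way. The proof uses no splitting of $\Gamma$ and no subgroup of finite index. Here are some groups to which it applies.

\begin{mcor}\label{cor:examples}
Each of the following groups is the fundamental group of a complete Riemannian manifold with $K\leq-1$.
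\begin{enumerate}
\item The finitely presented, torsion-free simple groups of Burger and Mozes.
\item Any torsion-free subgroup of a cocompactly cubulated group.
\item Any Artin group whose defining graph is bipartite with all labels at least $3$, or is triangle-free without the label $3$.
\end{enumerate}
\end{mcor}

We can also prescribe the stable tangent bundle. It follows that every obstruction to smoothing a cubical metric, such as the one in \cite{DJL}, vanishes after multiplication by a Euclidean space.

\begin{mcor}\label{cor:stable}
Let $N$ be a smooth manifold without boundary which is homotopy equivalent to a compact nonpositively curved cube complex. Then, for all large $k$, the manifold $N\times\R^k$ has a complete Riemannian metric with $K\leq-1$.
\end{mcor}

One cannot ask for convex cocompactness in Theorem~\ref{thm:main}, since $\Gamma$ may contain $\mathbb{Z}^2$. One cannot ask for pinched negative curvature either, since $\Gamma$ may contain $F_2\times\mathbb{Z}$ (see \cite{Bow}). The lattices mentioned above show that cubes cannot be replaced by general Euclidean cells.

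\medskip

Our plan is to thicken $X$ to a manifold $Y$, by putting a Euclidean chamber at each vertex and joining the chambers by tubes along the cubes, and then to put a cusp metric on an open subset of $\R\times Y$. Three difficulties arise.

\medskip

The first one is local. Two tubes leaving a chamber must span a product region if the corresponding hyperplanes cross, and must avoid each other otherwise. We introduce one Euclidean coordinate for each pair of hyperplanes that do not cross, and attach the two tubes at opposite ends of that coordinate. Crossing hyperplanes then occupy orthogonal subspaces, and the concave corner at the foot of each tube can be straightened separately, by a piece that we call a lens.

\medskip

The second one is that the chambers at the two ends of an edge are different. We interpolate between them with a connection and a partition of unity, and this destroys both nonpositive curvature and convexity. In the cusp, we let the chambers shrink much faster than the cubes. The errors then fall into two kinds: those that are small compared with the curvature of the cusp, and those that are controlled by the Hessian of the function defining the chambers.

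\medskip

The last one is that the metric obtained in this way is incomplete. A single conformal change makes it complete and removes the errors of the second kind.

\medskip

Several ingredients are classical. Chambers are glued along facets as in Davis's reflection construction (see \cite{Dav}), and the use of warped products and convex functions goes back to Bishop and O'Neill (see \cite{BO}). Absorbing the curvature of a connection by negative curvature along the fibres is an idea from Anderson's work on vector bundles (see \cite{And}).

\medskip

\textbf{Outline of the article:} Section~\ref{sec:lens} constructs the lens, and Section~\ref{sec:chamber} the chamber of a finite graph. Section~\ref{sec:families} arranges chambers in families over $X$, and Section~\ref{sec:glue} glues them into the manifold $Y$. Section~\ref{sec:curv} contains the curvature estimates, and Section~\ref{sec:complete} the conformal change and the proof of Theorem~\ref{thm:main}. Section~\ref{sec:bundles} deals with torsion, and the corollaries are derived in Section~\ref{sec:cor}.

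\section{The lens}\label{sec:lens}

Fix integers $n>d\geq2$. Set $c=1/\sqrt d$, and choose $\alpha\in(0,\pi/2)$ with $c\sin\alpha>\cos\alpha$. Choose the following smooth functions:
\begin{itemize}
\item a convex function $\theta:\R\to[0,\infty)$, vanishing on $(-\infty,0]$, with $\theta(1)=1$,
\item a nonincreasing function $\vartheta:\R\to[0,\alpha]$, equal to $\alpha$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$,
\item a convex radial function $k:\R^{n-1}\to[0,\infty)$, with $k(\eta)=|\eta|$ for $|\eta|\geq1$.
\end{itemize}
Write $b=-\vartheta'$. On $\R^n=\R\times\R^{n-1}$, with coordinates $(\xi,\eta)$, define
$$A=1+b(\xi)k(\eta),\qquad g_{\rm lens}=A^2d\xi^2+|d\eta|^2,$$
$$F=|\eta|\cos\vartheta(\xi)-\int_\xi^0\sin\vartheta,\qquad B=\theta(F-1).$$

\begin{pro}\label{pro:lens}
The following hold.
\begin{enumerate}
\item The metric $g_{\rm lens}$ has $K\leq0$, and is Euclidean outside $\{-2\leq\xi\leq-1\}$.
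\item If $G$ is a positive semidefinite quadratic form in $\eta$, then its Hessian for $g_{\rm lens}$ is at least its Euclidean Hessian.
\item The function $B$ is smooth and convex for $g_{\rm lens}$. It vanishes for $|\eta|\leq1$, it is independent of $\xi$ for $\xi\geq-1$, and $\la\eta,\partial_\eta B\ra\geq B$.
\item For $\xi\leq-2$, we have $F\leq|\eta|\cos\alpha+(\xi+2)\sin\alpha$.
\item There is $R_0$ such that $|(\xi,\eta)|<R_0$ whenever $B\leq1$ and $-2\leq\xi\leq0$.
\end{enumerate}
\end{pro}

\begin{proof}
Let subscripts $i,j$ denote derivatives in $\eta$. In the coframe $(A\,d\xi,d\eta_1,\dots,d\eta_{n-1})$, the only nonzero connection forms are $\pm A_i\,d\xi$. So, if $(E_0,\dots,E_{n-1})$ is the dual frame, the curvature operator has matrix $-A_{ij}/A$ on the span of the $E_0\wedge E_i$ and vanishes on its orthogonal complement. Since $A$ is convex in $\eta$, this proves 1.

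The Hessian of a function $G$ has components
$$\Hess G(\partial_i,\partial_j)=G_{ij},\qquad \Hess G(\partial_\xi,\partial_i)=G_{\xi i}-\frac{A_i}{A}G_\xi,$$
$$\Hess G(\partial_\xi,\partial_\xi)=G_{\xi\xi}-\frac{A_\xi}{A}G_\xi+A\sum_iA_iG_i.$$
Since $\partial_\eta A$ is a nonnegative multiple of $\eta$, this proves 2.

On $\{|\eta|\geq1\}$ we have $F_\xi=A\sin\vartheta$, $F_i=\cos\vartheta\,\eta_i/|\eta|$ and $A_i=b\,\eta_i/|\eta|$. Hence $F_{\xi i}=A_i\sin\vartheta$ and $F_{\xi\xi}=A_\xi\sin\vartheta-Ab\cos\vartheta$. So the components of $\Hess F$ involving $\partial_\xi$ vanish, and $F$ is convex on this set. As $F\leq|\eta|$, the function $B$ is smooth and convex everywhere, and vanishes for $|\eta|\leq1$. For fixed $\xi$ it is a convex function of $\eta$ vanishing at $0$, and 3 follows.

Statement 4 follows from the definition of $F$. Under the assumptions of 5 we have $F\leq2$, so $|\eta|\cos\alpha\leq4$.
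\end{proof}

\section{The chamber of a graph}\label{sec:chamber}

Let $V$ be a simple graph with at most $d$ vertices, and let $e=(1,0)\in\R\times\R^{n-1}$. We write $u\nsim v$ when $u$ and $v$ are distinct and not adjacent.

\begin{defi}
A \emph{$V$-configuration} in $\R^D$ is a family of linear isometric embeddings $\iota_u:\R^n\to\R^D$, for $u\in V$, with the following property. Set $Y_u=\iota_u(\R^n)$ and $p_u=\iota_u(e)$. There are unit vectors $a_{uv}=-a_{vu}$, for $u\nsim v$, and an orthogonal decomposition
$$\R^D=Z_0\oplus\bigoplus_{u\in V}Z_u\oplus\bigoplus_{\{u,v\},\,u\nsim v}\R a_{uv}$$
such that $Y_u=Z_u\oplus\bigoplus_{v\nsim u}\R a_{uv}$ and $\la a_{uv},p_u\ra=c$. The space of $V$-configurations is denoted by $\Conf(V)$.
\end{defi}

Adjacent vertices have orthogonal subspaces, while $Y_u\cap Y_v=\R a_{uv}$ if $u\nsim v$. A configuration restricts to a configuration of any induced subgraph. Since $u$ has at most $d-1$ non-neighbours, we can write
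$$p_u=c_ua_u+c\sum_{v\nsim u}a_{uv},$$
where $a_u\in Z_u$ is a unit vector and $c_u\geq c$. Let $\cA$ be the orthonormal system formed by the $a_u$ and, up to sign, the $a_{uv}$. Set $c_a=c_u$ if $a=a_u$, and $c_a=c$ if $a=a_{uv}$. Let $y^\perp$ denote the projection of $y\in\R^D$ to the orthogonal complement of $\cA$.

\begin{lem}\label{lem:connected}
If $n=2d$ and $D=2d^2+d$, then $\Conf(V)$ is a $(d-1)$-connected compact manifold.
\end{lem}

\begin{proof}
Let $S_u$ be the space of orthonormal families in $\R^n$, indexed by the non-neighbours of $u$, whose members have scalar product $c$ with $e$. The projections of such a family to $e^\perp$ have a prescribed Gram matrix, which is positive definite because $(d-1)c^2<1$. So $S_u$ is a Stiefel manifold of frames of at most $d-1$ vectors in $\R^{2d-1}$.

The vectors $\iota_u^{-1}(a_{uv})$ define a map $\Conf(V)\to\prod_uS_u$. It is equivariant for $O(n-1)^V$, which is transitive on the base, so it is a fibre bundle. A point of the base determines the abstract Euclidean space $\bigoplus Z_u\oplus\bigoplus\R a_{uv}$, of dimension at most $2d^2$, and the fibre is the Stiefel manifold of its isometric embeddings in $\R^D$. Both base and fibre are $(d-1)$-connected.
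\end{proof}

Fix a configuration and a number $m>0$. For $y\in\R^D$ and $u\in V$, define
$$y_u=(\xi_u,\eta_u)=\iota_u^*(y)-me,\qquad A_u=A(y_u),\qquad B_u=B(y_u),$$
$$q(y)=|y^\perp|^2+\sum_{a\in\cA}\theta\big(|\la y,a\ra|-mc_a-R_0\big)^2.$$
Thus $\xi_u=\la y,p_u\ra-m$. The functions $\xi_u$, $A_u$, $B_u$ and $q$ depend only on the family of pairs $(Y_u,p_u)$. The function $q$ is proper, and convex for the Euclidean metric. The chamber is the set where $q+\sum B_u<1$ and all $\xi_u\leq0$.

\begin{lem}\label{lem:separation}
There is $R_1\geq R_0$, independent of $m$ and of $V$, such that if $q(y)\leq1$ and $|y_u|>R_1$, then $\xi_u<-2$ and $F(y_u)<0$. In particular, $A_u=1$ and $B_u=0$ near $y$.
\end{lem}

\begin{proof}
Let $z=\iota_u(y_u)$. Its coordinates along $a_u$ and along the $a_{uv}$ are at most $R_0+1$, and its component orthogonal to these vectors has norm at most $1$. So $z$ is within $C_0=\sqrt d\,(R_0+1)+1$ of a combination $z'$ of these vectors with nonpositive coefficients. As $\la z',p_u\ra\leq-c|z'|$, we get $\xi_u\leq-c|z|+2C_0$. When $|z|$ is large, this gives $\xi_u<-2$, and Proposition~\ref{pro:lens} gives
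$$F(y_u)\leq(\cos\alpha-c\sin\alpha)|z|+2C_0+2<0.$$
\end{proof}

We now fix $m>R_1/c$, and we call $u$ \emph{active} at $y$ if $|y_u|\leq R_1$.

\begin{lem}\label{lem:clique}
The vertices that are active at a given point form a clique. If $\Sigma$ is any clique and $y=\sum_{u\in\Sigma}m_up_u$ with $0\leq m_u\leq m$, then $q(y)=0$, and $\xi_v\leq0$ and $B_v=0$ for all $v\in V$.
\end{lem}

\begin{proof}
If $u\nsim v$, then $\la\iota_u(y_u),a_{uv}\ra+\la\iota_v(y_v),a_{vu}\ra=-2mc<-2R_1$, so $u$ and $v$ are not both active.

For the second statement, note that $y^\perp=0$ and that each $a\in\cA$ is orthogonal to all but at most one of the $p_u$, $u\in\Sigma$. Hence $q(y)=0$. If $v\in\Sigma$, then $\eta_v=0$ and $\xi_v\leq0$. If $v\notin\Sigma$, then $\la p_u,p_v\ra\in\{0,-c^2\}$ for $u\in\Sigma$, so $\xi_v\leq-m$ and Lemma~\ref{lem:separation} applies.
\end{proof}

For a clique $\Sigma$, the metric $|dy|^2+\sum_{u\in\Sigma}(A_u^2-1)d\xi_u^2$ is a product of lenses and of a Euclidean space. So it has $K\leq0$, and each $B_u$, $u\in\Sigma$, is convex for it.

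\begin{lem}\label{lem:convex}
Let $\Sigma$ be a clique, and assume that $\xi_u\leq0$ and $B_u\leq1$ at $y$ for all $u\in\Sigma$. For the metric above and any tangent vector $z$ at $y$, we have
$$\Hess q(z,z)\geq2|z^\perp|^2\qquad\text{and}\qquad dq(z)^2\leq2q(y)\Hess q(z,z).$$
If moreover $\xi_u=0$ for some $u\in\Sigma$, then $dq(p_u)$ vanishes near $y$.
\end{lem}

\begin{proof}
The function $q$ is a sum of squares of functions that are linear, or convex and nonnegative. By the Cauchy--Schwarz inequality, both inequalities hold for its Euclidean Hessian. So it suffices to show that the lenses do not decrease the Hessian of any summand.

The function $|y^\perp|^2$ is a sum of positive semidefinite quadratic forms, one in each $\eta_u$ for $u\in\Sigma$ and one on the Euclidean factor. So Proposition~\ref{pro:lens} applies to it. A vector $a\in\cA$ lies either in the Euclidean factor or in exactly one $Y_u$ with $u\in\Sigma$. In the latter case, either $\xi_u<-2$ and this factor is Euclidean near $y$, or $|y_u|<R_0$ and the summand indexed by $a$ vanishes near $y$. This last remark also proves the final assertion.
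\end{proof}

\section{The families of chambers}\label{sec:families}

Let $X$ and $\Gamma$ be as in Theorem~\ref{thm:main}, and take $n=2d$ and $D=2d^2+d$. Note that $\dim X\leq d$ and that $\Gamma$ acts freely on the set of cubes.

For a closed cube $\tau$, let $H_\tau$ be the set of hyperplanes crossing $\tau$, and let $V_\tau$ be the set of hyperplanes whose carrier contains $\tau$. We make $V_\tau$ a graph by joining hyperplanes that cross. It has at most $d$ vertices. In a CAT(0) cube complex, edges at a vertex span a cube as soon as their hyperplanes pairwise cross (see \cite{Sag}, \cite{HW}). This has two consequences.
\begin{enumerate}
\item[(a)] If $\rho\subset\tau$, then $V_\tau$ consists of the $u\in V_\rho$ for which $H_\tau\cup\{u\}$ is a clique.
\item[(b)] Every clique of $V_\rho$ containing $H_\rho$ is equal to $H_\tau$ for a unique cube $\tau\supset\rho$.
\end{enumerate}

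We write $t_i\in[0,1]$, $i\in H_\tau$, for the coordinates on $\tau$. A smooth map on $\tau$ is \emph{$\varepsilon$-collared} if, for each $i$, it is independent of $t_i$ where $t_i\leq\varepsilon$ and where $t_i\geq1-\varepsilon$.

\begin{pro}\label{pro:family}
There exist $\delta\in(0,1/16)$ and a $\Gamma$-equivariant family of $8\delta$-collared maps $\cC_\tau:\tau\to\Conf(V_\tau)$ such that $\cC_\rho(x)$ restricts to $\cC_\tau(x)$ whenever $x\in\rho\subset\tau$. Up to isomorphisms of cubes and graphs, only finitely many maps $\cC_\tau$ occur.
\end{pro}

\begin{proof}
Here $\Gamma$ acts trivially on $\R^n$ and $\R^D$. We use induction on $\dim\tau$. The maps chosen on the proper faces are $\varepsilon$-collared for some $\varepsilon$, and by restriction they define a collared map from the $\varepsilon$-neighbourhood of $\partial\tau$ to $\Conf(V_\tau)$. By Lemma~\ref{lem:connected} it extends continuously to $\tau$. We smooth the extension without changing it on the $\varepsilon/2$-neighbourhood of $\partial\tau$. By induction there are finitely many extension problems up to isomorphism. We solve each of them once, use the solution on one cube of each orbit, and translate by $\Gamma$.
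\end{proof}

If $\rho$ is a face of $\tau$, we extend $\cC_\rho$ by projection to the points of $\tau$ whose coordinates transverse to $\rho$ are within $8\delta$ of those of $\rho$. At such a point, $\cC_\rho$ restricts to $\cC_{\rho'}$ for all $\rho\subset\rho'\subset\tau$. We write $q_\rho(x,y)$ for the function $q$ of $\cC_\rho(x)$.

\medskip

Choose a smooth $\beta_0:[0,1]\to[0,1]$, equal to $1$ on $[0,4\delta]$ and to $0$ on $[5\delta,1]$. Set $\beta_1(t)=\beta_0(1-t)$ and $\beta_I=1-\beta_0-\beta_1$. A face of $\tau$ is a product $\rho=\prod\rho_i$ with $\rho_i\in\{0,1,I\}$, and we set $\chi_\rho=\prod\beta_{\rho_i}(t_i)$. Extending $\chi_\rho$ by $0$ on the cubes that do not contain $\rho$, we get a partition of unity on $X$. We define a second one $(\chi'_\rho)$ in the same way, with $6\delta,7\delta$ in place of $4\delta,5\delta$.

The group $O(D)$ is transitive on the families $(Y_u,p_u)_{u\in V_\rho}$ that come from configurations. As $\rho$ is contractible, there is a metric connection $\nabla^\rho$ on $\rho\times\R^D$ for which all the $Y_u$ and $p_u$ of $\cC_\rho$ are parallel. We choose these connections equivariantly, from finitely many models. On $\tau\times\R^D$, we pull them back by projection and set
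$$\nabla=\sum_{\rho\subset\tau}\chi'_\rho\nabla^\rho.$$
This is a metric connection, and it is compatible with restriction to faces.

At a point $x\in\tau$, call a coordinate $t_i$ \emph{outer} if $t_i(x)<3\delta$ or $t_i(x)>1-3\delta$, and \emph{inner} otherwise.

\begin{lem}\label{lem:parallel}
Every $x\in\tau$ has a neighbourhood in $\tau$ on which the following hold, for some face $\rho_0$ of $\tau$.
\begin{enumerate}
\item The map $\cC_{\rho_0}$ is defined, and $\chi_\rho$ vanishes unless $\rho\supset\rho_0$.
\item For all $u\in V_{\rho_0}$, the subbundle $Y_u$ and the section $p_u$ are $\nabla$-parallel.
\item The map $\cC_{\rho_0}$, the functions $\chi_\rho$ and the connection $\nabla$ are pulled back by the projection forgetting the outer coordinates.
\end{enumerate}
\end{lem}

\begin{proof}
Define $\rho_0$ by setting $t_i=0$ when $t_i(x)<6\delta$, and $t_i=1$ when $t_i(x)>1-6\delta$. Near $x$, the function $\chi_\rho$ vanishes unless $\rho\supset\rho_0$, and $\chi'_\rho$ vanishes unless $\rho\subset\rho_0$. Neither depends on the outer coordinates. The three statements follow.
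\end{proof}

\section{The gluing construction}\label{sec:glue}

For each cube $\tau$, define on $\tau\times\R^D$
$$f_\tau(x,y)=\sum_{u\in V_\tau}B_u(x,y)+\sum_{\rho\subset\tau}\chi_\rho(x)q_\rho(x,y),$$
$$\ov Y_\tau=\{f_\tau\leq1,\ \ \xi_u\leq0\text{ for }u\in V_\tau,\ \ \xi_w=0\text{ for }w\in H_\tau\}.$$
At each point of $\ov Y_\tau$, some $\rho$ with $\chi_\rho(x)>0$ satisfies $q_\rho\leq1$. So $\ov Y_\tau$ is compact, and $|y|$ is bounded on it independently of $\tau$.

\begin{lem}\label{lem:faces}
Let $x\in\rho\subset\tau$. Then $(x,y)\in\ov Y_\tau$ if and only if $(x,y)\in\ov Y_\rho$ and $\xi_w=0$ for all $w\in H_\tau$. In this case:
\begin{enumerate}
\item The active vertices of $V_\rho$ form a clique $\Sigma$ with $H_\tau\subset\Sigma\subset V_\tau$.
\item For $u\in V_\rho\smallsetminus\Sigma$, we have $\xi_u<-2$, $A_u=1$ and $B_u=0$ near $(x,y)$.
\item We have $f_\rho(x,y)=f_\tau(x,y)$.
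\end{enumerate}
\end{lem}

\begin{proof}
Assume that $(x,y)\in\ov Y_\tau$. Choose $\rho'$ with $\chi_{\rho'}(x)>0$ and $q_{\rho'}(x,y)\leq1$. Then $\rho'\subset\rho$, and Lemma~\ref{lem:separation} applied to $\cC_{\rho'}(x)$ gives 2. In particular every $w\in H_\tau$ is active, so 1 follows from Lemma~\ref{lem:clique} and (a). Statements 1 and 2 imply 3, and they also imply that $(x,y)\in\ov Y_\rho$. The converse holds because $f_\tau\leq f_\rho$ over $\rho$.
\end{proof}

The functions $f_\tau$ thus define a continuous function $f$ on $\bigcup_\tau\ov Y_\tau\subset X\times\R^D$. Let $Y$ be the subset where $f<1$.

\medskip

Let $\lambda\geq1$ be a parameter. For $s<0$, set
$$r=e^s,\qquad L=\lambda e^{s/4}.$$
These will be the scales of the chambers and of the cubes. They satisfy
\begin{equation}\label{eq:scales}
r/L^j\leq1/\lambda\qquad\text{for }1\leq j\leq4.
\end{equation}
Choose a smooth $\psi:\R\to[0,1]$ with $\psi(1-t)=\psi(t)$, vanishing for $t\leq\delta$ and equal to $1$ on $[2\delta,1-2\delta]$. Set $\ell(s,t)=(1-\psi(t))r+\psi(t)L$. On $(-\infty,0)\times(Y\cap\ov Y_\tau)$, define
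\begin{equation}\label{eq:metric}
g=ds^2+\sum_{i\in H_\tau}\ell(s,t_i)^2dt_i^2+r^2\Big(|\nabla y|^2+\sum_{u\in V_\tau}(A_u^2-1)\,d\xi_u^2\Big).
\end{equation}
Here $\nabla y=dy+\omega y$, where $\omega$ is the connection form of $\nabla$. Since $p_u$ is parallel, we have $d\xi_u=\la\nabla y,p_u\ra$.

\begin{pro}\label{pro:manifold}
The space $Y$ is a smooth $D$-manifold without boundary, $f$ is smooth, and $g$ is a smooth $\Gamma$-invariant Riemannian metric on $(-\infty,0)\times Y$.

More precisely, extend the data on a cube $\tau$ to $\R^{H_\tau}$ by making them constant beyond the collars. Then each point of $Y$ has a neighbourhood identified, for some $\tau$, with an open subset of
$$T_\tau=\{(t,y)\in\R^{H_\tau}\times\R^D\mid\xi_w=0\text{ for }w\in H_\tau\}.$$
The point corresponds to a point of $\ov Y_\tau$, the function $f$ corresponds to $f_\tau$, and $g$ is given by \eqref{eq:metric}.
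\end{pro}

\begin{proof}
Let $(x_0,y_0)\in Y$, and let $\rho$ be the smallest cube containing $x_0$. By Lemma~\ref{lem:faces}, the set of $w\in V_\rho$ with $\xi_w=0$ is a clique containing $H_\rho$. By (b), it is $H_\tau$ for some $\tau\supset\rho$, and $(x_0,y_0)\in\ov Y_\tau$. Write $H=H_\tau\smallsetminus H_\rho$, and choose coordinates such that $\rho=\{t_w=0\text{ for }w\in H\}$.

Near $(x_0,y_0)$, the functions $\xi_u$ with $u\in V_\rho\smallsetminus H_\tau$ are negative. So nearby points of $Y$ lie over $\tau$, and by Lemma~\ref{lem:faces} the set $Y$ is locally given in $\tau\times\R^D$ by
$$\xi_w=0\ \text{ for }w\in H_\rho,\qquad \xi_w\leq0\leq t_w\ \text{ and }\ t_w\xi_w=0\ \text{ for }w\in H.$$
The data do not depend on the $t_w$, $w\in H$. So the map
$$(t,y)\longmapsto(t',y')=\Big((t_w+\xi_w)_{w\in H_\tau},\ y-\sum_{w\in H}\xi_wp_w\Big)$$
is a homeomorphism from a neighbourhood of $(x_0,y_0)$ in $Y$ to a neighbourhood of the same point in $T_\tau$. The chart centred at a nearby point differs from this one only by reading some of the negative coordinates $t'_w$ as the fibre coordinates $\xi_w$. So these charts form a smooth atlas.

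Let $w\in H$. Near our point we have $A_w=1$ and $\ell(s,t'_w)=r$. Moreover, none of the functions $A_u$, $B_u$, $q_{\rho'}$ varies in the direction $p_w$. For inactive $u$ this is Lemma~\ref{lem:faces}, for active $u\neq w$ it holds because $Y_u\perp Y_w$, for $u=w$ it is Proposition~\ref{pro:lens}, and for $q_{\rho'}$ it is Lemma~\ref{lem:convex}. Finally,
$$|\nabla y|^2=|\nabla y'|^2+\sum_{w\in H}d\xi_w^2.$$
So $t'_w$ contributes $r^2(dt'_w)^2$ to $g$ on both sides of $\{t'_w=0\}$, and $f$ and $g$ have the stated form.
\end{proof}

\begin{lem}\label{lem:section}
There is a continuous $\Gamma$-equivariant map $\sigma:X\to Y$ with $f\circ\sigma=0$.
\end{lem}

\begin{proof}
Let $\kappa:X\to X$ apply, to each coordinate of each cube, the map that sends $[0,1/3]$ to $0$, sends $[2/3,1]$ to $1$, and is affine in between. For $x\in\tau$, set
$$\sigma(x)=\Big(\kappa(x),\ m\sum_{w\in H_\tau}\min(3t_w,1,3-3t_w)\,p_w(\kappa(x))\Big).$$
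This is equivariant and compatible with faces. Let $\rho$ be the smallest cube containing $\kappa(x)$. For $w\in H_\rho$ we have $1/3<t_w<2/3$, so $\xi_w=0$ at $\sigma(x)$. By Lemma~\ref{lem:clique}, the point $\sigma(x)$ lies in $\ov Y_\rho$ and $f(\sigma(x))=0$.
\end{proof}

\section{The curvature estimates}\label{sec:curv}

From now on, $C$ and the constants implicit in $O(\cdot)$ are independent of $\lambda$ and of the point under consideration. Such uniform bounds are available because $|y|$ is bounded and our data come from finitely many models.

\medskip

Fix a point $o=(s_0,x_0,y_0)$ and a chart $T_\tau$ around it, with $(x_0,y_0)\in\ov Y_\tau$. Trivialize the bundle by $\nabla$-parallel transport along the rays issuing from $x_0$. By Lemma~\ref{lem:parallel}, the functions $\xi_u$, $A_u$, $B_u$ and $q_\rho$ now depend on $y$ only. The chart becomes an open subset of $\R^{H_\tau}\times\Phi$, where $\Phi=\{\xi_w=0\text{ for }w\in H_\tau\}$ is an affine subspace of $\R^D$, and
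$$f=\sum_{u\in\Sigma}B_u(y)+\sum_\rho\chi_\rho(t)q_\rho(y).$$
Here $\Sigma$ is the active clique at $(x_0,y_0)$. Near $y_0$, the space $\Phi$ with the metric
$$g_\Phi=|dy|^2+\sum_{u\in\Sigma}(A_u^2-1)d\xi_u^2$$
is a Riemannian factor of the metric of Lemma~\ref{lem:convex}. So it has $K\leq0$, the $B_u$ are convex on it, and Lemma~\ref{lem:convex} applies to each $q_\rho$.

The connection form is $\omega=\sum\omega_i\,dt_i$. Like the $\chi_\rho$, it involves only inner coordinates, for which $\ell=L$. It vanishes at $x_0$, and its first two derivatives there are bounded. Each $\omega_i$ is skew-symmetric, preserves $Y_u$ and kills $p_u$ for all $u\in V_{\rho_0}$. Hence it kills the system $\cA$ of $\cC_\rho$ for every $\rho\supset\rho_0$. The same holds for the matrices $\Omega_{ij}=\partial_j\omega_i(x_0)$.

For $z\in T_{y_0}\Phi$, set
$$Q(z)=\sum_\rho\chi_\rho(x_0)\Hess_\Phi q_\rho(z,z).$$
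Note that $0\leq Q(z)\leq\Hess_\Phi f(z,z)$.

\begin{lem}\label{lem:three}
At $(x_0,y_0)$, the following hold.
\begin{enumerate}
\item $|\la\Omega_{ij}z,z'\ra|\leq C(Q(z)+Q(z'))$.
\item $|\partial_i\,d_yf(z)|^2\leq CQ(z)$.
\item $f\leq C|d_yf|_\Phi$.
\end{enumerate}
\end{lem}

\begin{proof}
For each $\rho$ with $\chi_\rho(x_0)>0$, we have $\la\Omega_{ij}z,z'\ra=\la\Omega_{ij}z^\perp,z'^\perp\ra$, where the projections are those of $\cC_\rho$. We apply Lemma~\ref{lem:convex} and average over $\rho$ to obtain 1.

The function $\chi_\rho$ is nonnegative on $\R^{H_\tau}$ and has bounded second derivatives, so $|\partial_i\chi_\rho|^2\leq C\chi_\rho$. Since $\partial_i\,d_yf(z)=\sum\partial_i\chi_\rho\,dq_\rho(z)$, statement 2 follows from Lemma~\ref{lem:convex}.

Let $y^*=\sum_{u\in\Sigma}\la y_0,p_u\ra p_u$. Its coefficients lie in $[m-R_1,m]$, so $q_\rho(y^*)=0$ by Lemma~\ref{lem:clique}. The vector $z=y_0-y^*$ is bounded and tangent to $\Phi$. Euclidean convexity gives $dq_\rho(z)\geq q_\rho(y_0)$. For $u\in\Sigma$ we have $\iota_u^*(z)=(0,\eta_u)$, so $dB_u(z)\geq B_u$ by Proposition~\ref{pro:lens}. Hence $d_yf(z)\geq f$.
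\end{proof}

To a $g$-unit vector $U$ at $o$ we associate its \emph{vertical part} $z=r\,dy(U)$, which satisfies $|z|_\Phi\leq1$.

\begin{pro}\label{pro:curvature}
If $U_1,U_2$ are orthonormal at $o$, with vertical parts $z_1,z_2$, then
$$K_g(U_1,U_2)\leq-\frac1{16}+\frac C\lambda+\frac{C}{L^2}\big(Q(z_1)+Q(z_2)\big).$$
\end{pro}

\begin{proof}
Consider first the untwisted metric
$$g_0=ds^2+\sum_i\ell_i^2dt_i^2+r^2g_\Phi,\qquad\ell_i=\ell(s,t_i).$$
Let a prime denote $\partial_s$. Its curvature operator is the sum of the contribution of $(\Phi,r^2g_\Phi)$, which is nonpositive on planes, and of a diagonal operator with entries among
$$-1,\qquad-\ell_i'/\ell_i,\qquad-\ell_i''/\ell_i,\qquad-\ell_i'\ell_j'/(\ell_i\ell_j).$$
The dependence of $\ell_i$ on $t_i$ produces no further term, since the corresponding connection form is $\ell_i'\,dt_i$. We have $1/4\leq\ell_i'/\ell_i\leq1$ and $\ell_i''/\ell_i\geq1/16$, so $K_{g_0}\leq-1/16$.

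\medskip

The difference $h=g-g_0=2r^2\la\omega y,dy\ra+r^2|\omega y|^2$ vanishes at $o$. Let $\mathsf D$ be the Levi-Civita connection of $g_0$. Computing in $g_0$-normal coordinates at $o$, we get
\begin{align*}
K_g(U_1,U_2)-K_{g_0}(U_1,U_2)={}&\mathsf D^2_{U_1U_2}h(U_1,U_2)-\tfrac12\mathsf D^2_{U_1U_1}h(U_2,U_2)\\
&-\tfrac12\mathsf D^2_{U_2U_2}h(U_1,U_1)+O(|\mathsf Dh|^2).
\end{align*}
Translate the inner coordinates so that they vanish at $x_0$. Then
$$h=2\sum_{i,j}t_j\,dt_i\cdot\alpha_{ij}+h_2,\qquad\alpha_{ij}=r^2\la\Omega_{ij}y,dy\ra,$$
where $h_2$ vanishes to second order in $t$. At $o$ we have $\mathsf Dh_2=0$ and $|\mathsf D^2h_2|=O(r/L^3+r^2/L^4)$.

For inner coordinates, $|dt_i|=1/L$ and $|\mathsf Ddt_i|=O(1/L)$. Also $|\alpha_{ij}|=O(r)$. The vector field $\Omega_{ij}y$ is Killing for $g_0$ and is dual to $\alpha_{ij}$, so $\mathsf D\alpha_{ij}=\frac12d\alpha_{ij}$. For unit vectors $U,U'$ with vertical parts $z,z'$, this gives
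$$\mathsf D_U\alpha_{ij}(U')=\la\Omega_{ij}z,z'\ra+O(r).$$
We deduce that, at $o$,
\begin{equation}\label{eq:christoffel}
|\mathsf Dh|=O(r/L^2),
\end{equation}
and that each of the three second derivatives of $h$ above is
$$O\Big(\frac r{L^2}+\frac r{L^3}+\frac{r^2}{L^4}+\frac1{L^2}\sum_{i,j}|\la\Omega_{ij}z_1,z_2\ra|\Big).$$
We have used here that $\la\Omega_{ij}z,z\ra=0$. We conclude by \eqref{eq:scales} and Lemma~\ref{lem:three}.
\end{proof}

We will cut out the final manifold with the function
$$P=1-f-e^s.$$

\begin{pro}\label{pro:hessian}
We have $|\Hess_gs|\leq C$. If $\lambda$ is large, then every unit vector $U$ at $o$, with vertical part $z$, satisfies
$$\Hess_gP(U,U)\leq-\frac{Q(z)}{2r^2}+2|dP(U)|+E,\qquad\text{where }E=C\Big(\frac1L+\frac1{L^2}\Big).$$
\end{pro}

\begin{proof}
By \eqref{eq:christoffel}, the Hessians of a function $G$ for $g$ and for $g_0$ differ at $o$ by $O(|dG|\,r/L^2)$. The form $\Hess_{g_0}s$ kills $\partial_s$ and has eigenvalues in $[1/4,1]$ on $\partial_s^\perp$. So $\Hess_gs$ is bounded, and $\Hess_ge^s=e^s(ds^2+\Hess_gs)\geq0$ when $\lambda$ is large.

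Set $U^i=L\,dt_i(U)\in[-1,1]$ for the inner coordinates. Since $f$ is independent of $s$ and of the outer coordinates, we have
\begin{align*}
\Hess_{g_0}f(U,U)={}&\frac{\Hess_\Phi f(z,z)}{r^2}+\frac2{rL}\sum_iU^i\,\partial_i\,d_yf(z)+\frac1{L^2}\sum_{i,j}U^iU^j\partial_i\partial_jf\\
&-2\,ds(U)\Big(d_yf(U)+\frac14d_tf(U)\Big).
\end{align*}
The first term is at least $Q(z)/r^2$. By Lemma~\ref{lem:three}, the second one is at least $-Q(z)/(2r^2)-C/L^2$. The third one is $O(1/L^2)$, and the last one is $-2\,ds(U)df(U)+O(1/L)$. As $|df|=O(1/r)$, passing from $g_0$ to $g$ costs $O(1/L^2)$. Therefore
$$\Hess_gP(U,U)\leq-\frac{Q(z)}{2r^2}+2\,ds(U)df(U)+E.$$
Finally, $ds(U)df(U)=-ds(U)dP(U)-e^sds(U)^2\leq|dP(U)|$.
\end{proof}

\section{The complete metric}\label{sec:complete}

Let $M_0$ be the component of $\{P>0\}\subset(-\infty,0)\times Y$ that contains $\{-1\}\times\sigma(X)$. It is $\Gamma$-invariant. Let $\Lambda$ be four times the constant $C$ of Proposition~\ref{pro:curvature}, and define on $M_0$
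$$\mu=\Lambda\frac{r^2}{L^2}=\frac{\Lambda}{\lambda^2}e^{3s/2},\qquad\hat g=\Big(1+\frac\mu P\Big)^2g.$$

\begin{lem}\label{lem:complete}
The metric $\hat g$ is complete.
\end{lem}

\begin{proof}
Consider a path of finite $\hat g$-length. Since $\hat g\geq g\geq ds^2$, it stays in some region $\{s\geq s_1\}$. There, all the factors $\ell$ are at least $e^{s_1}$, so its projection to $X$ has finite length and meets finitely many cubes. In that region $\mu$ is bounded below and $|dP|_g$ is bounded above. As $\hat g\geq(\mu/P)^2g$, the function $\log P$ is bounded along the path. So the path stays in a compact subset of $M_0$.
\end{proof}

\begin{pro}\label{pro:negative}
If $\lambda$ is large, then $\hat g$ has negative sectional curvature.
\end{pro}

\begin{proof}
Write $\hat g=e^{2\varphi}g$, where $\varphi=\log(1+e^J)$ and $J=\log(\mu/P)$. Set
$$\nu=\frac\mu{P+\mu}\in(0,1),\qquad\zeta=dJ=\frac32ds-\frac{dP}P=\Big(\frac32+\frac rP\Big)ds+\frac{df}P.$$
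All norms and Hessians are taken for $g$. We have $d\varphi=\nu\zeta$ and $\Hess\varphi=\nu\Hess J+\nu(1-\nu)\zeta^2$. Moreover,
$$\Hess J=\frac32\Hess s-\frac{\Hess P}P+\Big(\frac{dP}P\Big)^2.$$
Let $U$ be a unit vector with vertical part $z$. Substituting $dP/P=\frac32ds-\zeta$ and using Proposition~\ref{pro:hessian}, we get
$$\Hess J(U,U)\geq\zeta(U)^2-5|\zeta(U)|-C+\frac{Q(z)}{2r^2P}-\frac EP.$$

For an orthonormal pair $U_1,U_2$, the formula for a conformal change reads
$$e^{2\varphi}K_{\hat g}(U_1,U_2)=K_g(U_1,U_2)-\sum_{j=1}^2\big(\Hess\varphi(U_j,U_j)-d\varphi(U_j)^2\big)-|d\varphi|^2.$$
Assume that $\lambda^2\geq\Lambda$. Then $P+\mu\leq2$, so $\nu/(2r^2P)\geq\Lambda/(4L^2)$. By the choice of $\Lambda$, the terms in $Q(z_j)$ coming from $\Hess\varphi$ absorb those of Proposition~\ref{pro:curvature}. We are left with
\begin{equation}\label{eq:final}
e^{2\varphi}K_{\hat g}(U_1,U_2)\leq-\frac1{16}+\frac C\lambda+S_1+S_2,
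\end{equation}
where
$$S_1=\frac{2\nu E}P-\frac14\nu^2|\zeta|^2,$$
$$S_2=\nu\sum_{j=1}^2\Big(C+5|\zeta(U_j)|-2(1-\nu)\zeta(U_j)^2\Big)-\frac34\nu^2|\zeta|^2.$$

\medskip

\textbf{Claim:} If $P\leq1/2$, then $|\zeta|\geq1/(CrP)$.

Indeed, we then have $r\geq1/4$ or $f\geq1/4$. In the first case, $\zeta(\partial_s)\geq r/P\geq1/(16rP)$. In the second case, $|\zeta|\geq|d_yf|_\Phi/(rP)$, and Lemma~\ref{lem:three} applies.

\medskip

Let us bound $S_1$. If $P\geq1/2$, then $\nu E/P\leq4\mu E\leq C/\lambda^2$ by \eqref{eq:scales}. If $P\leq1/2$, the claim and \eqref{eq:scales} give $\nu E/P\leq CrE\,\nu|\zeta|\leq(C/\lambda)\,\nu|\zeta|$. In both cases, $S_1\leq C/\lambda^2$.

Let us bound $S_2$. If $\nu\leq1/2$, then $S_2\leq2\nu(C+25/4)$. So there is $\varepsilon\in(0,1/2]$, independent of $\lambda$, such that $S_2\leq1/32$ whenever $\nu\leq\varepsilon$. Assume now that $\nu\geq\varepsilon$. Then $P\leq\mu/\varepsilon\leq\Lambda/(\varepsilon\lambda^2)$. For large $\lambda$ the claim applies, and gives
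$$\nu|\zeta|\geq\frac{\varepsilon^2\lambda^2}{C\Lambda}.$$
Since $S_2\leq2C+10\nu|\zeta|-\frac34\nu^2|\zeta|^2$, we get $S_2\leq0$ when $\lambda$ is large.

The right-hand side of \eqref{eq:final} is therefore at most $-1/32+C/\lambda$ everywhere.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{thm:main}.}
Fix $\lambda$ large. By Lemma~\ref{lem:complete} and Proposition~\ref{pro:negative}, the universal cover $\widetilde M_0$ of $(M_0,\hat g)$ is a Hadamard manifold of dimension $D+1$. As $X$ is simply connected, the map $x\mapsto(-1,\sigma(x))$ lifts to $\tilde\sigma:X\to\widetilde M_0$. Each $\gamma\in\Gamma$ has a unique lift $\tilde\gamma$ to $\widetilde M_0$ with $\tilde\gamma\tilde\sigma=\tilde\sigma\gamma$, and this defines an isometric action of $\Gamma$. The composition $\widetilde M_0\to Y\to X$ is continuous and equivariant, so this action is proper and free.

The warped product $\widetilde M=(\R\times\widetilde M_0,\ dt^2+e^{2t}\hat g)$ is complete and has $K\leq-1$ (see \cite{BO}). The quotient $M=\widetilde M/\Gamma$ has dimension $D+2=2d^2+d+2$. Since $X$ and $\widetilde M$ are contractible, $\tilde\sigma$ induces a homotopy equivalence $X/\Gamma\to M$.
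\hfill\qed

\section{The construction with vector bundles}\label{sec:bundles}

Assume now that $\Gamma$ acts properly and cocompactly on $X$, so that the valence is again bounded by some $d\geq2$. We replace $\R^{n-1}$ and $\R^D$ by the fibres $\cF_x$ and $\cE_x$ of two Euclidean $\Gamma$-vector bundles over $X$.

Such a bundle is given by an equivariant map from $X$ to a Grassmannian of $\R[\Gamma]^j$, for some $j$, that sends each cube into a finite-dimensional Grassmannian. By induction on the finitely many orbits of cubes, this map is equivariantly homotopic to one that is smooth and collared on each cube. We always use such representatives. Over a collar the bundle is then pulled back from the face, so collared sections make sense. A configuration at $x$ now consists of embeddings $\iota_u:\R\oplus\cF_x\to\cE_x$.

Suppose that we have an equivariant family $(\cC_\tau)$ as in Proposition~\ref{pro:family}. We can make each $\nabla^\rho$ invariant by averaging it over the finite stabilizer of $\rho$. The rest of Sections~\ref{sec:families} to~\ref{sec:complete} uses the bundles only through local trivializations, and uses freeness only to know that the final action is free. So it produces a proper isometric action of $\Gamma$ on a Hadamard manifold with $K\leq-1$.

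\medskip

\noindent\textbf{Proof of Theorem~\ref{thm:torsion}.}
It remains to find bundles for which Proposition~\ref{pro:family} holds. L\"uck and Oliver proved (see \cite[Section 2]{LO}) that a finite-dimensional proper $\Gamma$-CW-complex with stabilizers of bounded order carries a $\Gamma$-vector bundle $\mathcal R$ whose fibre at each point is a nonzero multiple of the regular representation of the stabilizer. We apply this to the barycentric subdivision of $X$, and view $\mathcal R$ as a real bundle. Take $\cF=\mathcal R^i$ and $\cE=\mathcal R^j$, with $i$ large and then $j$ large.

Let $G$ be a subgroup of the stabilizer of a cube $\tau$ that fixes a point $x\in\tau$. As in Lemma~\ref{lem:connected}, the space of $G$-invariant $V_\tau$-configurations at $x$ is a fibre bundle. Its base is a product over representatives $u$ of the $G$-orbits in $V_\tau$. The factor indexed by $u$ is the space of $G_u$-equivariant isometric embeddings in $\cF_x$ of a representation of dimension less than $d$. Its fibre is the space of $G$-equivariant isometric embeddings in $\cE_x$ of a representation of dimension at most $dn$.

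Decomposing into isotypic components, we see that these spaces are products of real, complex and quaternionic Stiefel manifolds. They are nonempty and $(d-1)$-connected by the choice of $i$ and $j$. Hence an invariant family of configurations given near $\partial\tau$ extends invariantly to $\tau$, one orbit of simplices of an invariant triangulation at a time. We smooth it equivariantly, relative to a collar. So the induction of Proposition~\ref{pro:family} goes through.
\hfill\qed

\section{Proofs of the corollaries}\label{sec:cor}

\noindent\textbf{Proof of Corollary~\ref{cor:examples}.}
\begin{enumerate}
\item These groups act freely and cocompactly on a product of two regular trees (see \cite{BM}), so Theorem~\ref{thm:main} applies.
\item A proper action of a torsion-free group is free, so this follows from Theorem~\ref{thm:torsion}.
\item Haettel (see \cite{Hae}) realizes each of these groups as the fundamental group of a non-compact nonpositively curved cube complex. It is glued from finitely many pieces, each covered by the product of a Euclidean space with a complex of bounded valence. So it has bounded valence, and Theorem~\ref{thm:main} applies.\hfill\qed
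\end{enumerate}

\medskip

\noindent\textbf{Proof of Corollary~\ref{cor:stable}.}
We use Mazur's stable equivalence theorem, in the form that allows open manifolds (see \cite{Maz}, \cite{Hir}). It states that if a homotopy equivalence between two smooth manifolds without boundary, of the same dimension, preserves the stable tangent bundle, then their products with $\R^k$ are diffeomorphic for large $k$.

Let $X/\Gamma$ be the compact cube complex, and let $M$ be the manifold constructed in Section~\ref{sec:complete}. Pull back $TM$ and $TN$ to $X/\Gamma$ by the given homotopy equivalences. Since $X/\Gamma$ is compact, there is a vector bundle $W$ over it such that $TM\oplus W$ is stably isomorphic to $TN$.

Apply Section~\ref{sec:bundles} with $\cF$ trivial and $\cE=\R^D\oplus W$. We keep the configurations of Proposition~\ref{pro:family}, so that $W$ is added to $Z_0$, and we use direct sum connections. This adds the squared norm on $W$ to $f$. So the new manifold $M_0$ is an open disc bundle in the pull-back of $W$ over the old one. We thus obtain a complete manifold $M_W$ with $K\leq-1$, and a homotopy equivalence from $M_W$ to $N$ that preserves the stable tangent bundle.

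We equalize the dimensions by Euclidean factors. By Mazur's theorem, for every large $k$ there is $k'$ such that $N\times\R^k$ is diffeomorphic to $M_W\times\R^{k'}$. Applying $k'$ times the warped product used in the proof of Theorem~\ref{thm:main}, we get a complete metric with $K\leq-1$ on this manifold.
\hfill\qed

\end{document}
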